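\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\ma}{\mathbf a}
\newcommand{\ms}{\mathbf s}
\newcommand{\me}{\mathbf e}

\title[A curvature-free halfspace theorem]{A Curvature-Free Halfspace Theorem for Global Perimeter Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

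\begin{document}

\begin{abstract}
Let $X$ be a complete doubling space with a Poincar\'e inequality. We prove
that a global perimeter minimizer in $X\times\R$ whose nonempty boundary lies
above a horizontal slice is a horizontal halfspace. Neither parabolicity nor
a graphical structure is required. The theorem follows from a Harnack
inequality for the height of a minimizing boundary over a calibrated
foliation, which also yields the vertical halfspace theorem in the Heisenberg
groups $\mathbb H^n$, $n\ge2$. Over a manifold of nonnegative Ricci curvature
we obtain the sharp statement: sublinear growth on one side forces flatness,
and small linear growth forces the boundary to be a smooth entire graph. The
proof rests on a quantitative form of Yang's plane-peeling argument.
\end{abstract}

\maketitle

\section{Introduction}

An area-minimizing boundary in $\R^{n+1}$ that lies on one side of a
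hyperplane is a hyperplane. This theorem of Bombieri and Giusti \cite{BG} is
the geometric counterpart of Liouville's theorem for positive harmonic
functions. For $n=2$ it extends to all connected proper minimal surfaces
\cite{HM}. For $n\ge3$ the catenoid lies in a slab, so minimization is
essential. Liouville's theorem needs far less than Euclidean geometry: volume
doubling and a Poincar\'e inequality are enough \cite{SC,KS}. We ask whether
these two hypotheses on a space $X$ also give the halfspace theorem for
minimizing boundaries in $X\times\R$.

Earlier results in products fall into two groups. In the first, the base is
parabolic. Rosenberg--Schulze--Spruck \cite{RSS} proved the halfspace theorem
for proper minimal hypersurfaces over parabolic manifolds of bounded
curvature. The curvature assumption was weakened by
Colombo--Magliaro--Mari--Rigoli \cite{CMMR} and removed by Ding \cite{DingCap}.
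Cucinotta--Mondino \cite{CM} treated minimizing boundaries over parabolic
$\mathrm{RCD}(K,N)$ spaces, and Mazet \cite{Mazet} proved a version for
parabolic surfaces in more general three-manifolds. These arguments use a
maximum principle at infinity that already fails over $\R^3$.

In the second group, the hypersurface is an entire graph. Positive minimal
graphs are constant over manifolds with $\Ric\ge0$ \cite{CMMR,Ding21} and,
more generally, over doubling manifolds with a Poincar\'e inequality
\cite{Ding21}. Cucinotta \cite{Cuc} proved the same over $\mathrm{RCD}(0,N)$
spaces. For $\Ric\ge0$, Ding \cite{Ding25} replaced positivity by the optimal
assumption that the negative part grows sublinearly, improving on work of
Colombo--Gama--Mari--Rigoli \cite{CGMR}.

Neither group covers a nongraphical minimizer over a nonparabolic base. The
method of Bombieri and Giusti passes through Sobolev and Poincar\'e
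inequalities on the hypersurface itself. Ding \cite{DingP} obtained these for
minimal graphs over noncollapsed balls with a lower Ricci bound, and for
minimizing hypersurfaces in almost Euclidean balls; see also the recent
Michael--Simon inequality of Deng \cite{Deng}. Under doubling and Poincar\'e
assumptions alone, the monotonicity formula and the regularity theory behind
this method are missing.

Yang \cite{Yang} recently met the lack of monotonicity in a different problem,
the halfspace theorem for smooth elliptic anisotropic perimeters in
$\R^{n+1}$. His argument has three steps. A minimizer that touches a
supporting wall contains the wall in its boundary. Peeling off the wall leaves
a defect, which is again a minimizer. After a second blow-down the defect
touches the wall too, so the wall is counted twice, which is impossible for
the boundary of a set. We show that this mechanism can be run at a fixed
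scale, with errors, and that it then needs only doubling and Poincar\'e.

We first fix terminology. In a proper metric space $(N,d)$ with a Radon
measure $m$, the slope of a locally Lipschitz function is
$|\nabla f|(x)=\limsup_{x'\to x}|f(x')-f(x)|/d(x,x')$. Following \cite{Mir},
the perimeter of a Borel set $E$ in an open set $\Omega$ is
\[
 P(E;\Omega)=\inf\Bigl\{\liminf_i\int_\Omega|\nabla f_i|\,dm:\
 f_i\in\operatorname{Lip}_{\rm loc}(\Omega),\
 f_i\to\chi_E\text{ in }L^1_{\rm loc}(\Omega)\Bigr\}.
\]
On a Riemannian manifold this is the usual perimeter. We call $E$ a
\emph{minimizer in $\Omega$} if $P(E;\Omega')$ is finite and
$P(E;\Omega')\le P(F;\Omega')$ whenever $\Omega'$ is open and
$E\triangle F\Subset\Omega'\Subset\Omega$. A \emph{global minimizer} is a
minimizer in $N$. The \emph{boundary} $\Sigma_E$ is the closed set of points
all of whose neighborhoods meet both $E$ and $E^c$ in positive measure.

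A complete metric measure space $(X,d,\mu)$ is a \emph{PI space with constant
$\Lambda\ge1$} if, for all balls and all Lipschitz functions $f$,
\begin{equation}\label{eq:PI}
 0<\mu(B_{2r})\le\Lambda\mu(B_r)<\infty,
 \qquad
 \int_{B_r}|f-f_{B_r}|\,d\mu\le\Lambda r\int_{B_{\Lambda r}}|\nabla f|\,d\mu .
\end{equation}
Here $f_{B_r}$ is the mean value. We give $X\times\R$ the Euclidean product
distance and the product measure, and write $t$ for the last coordinate.

\begin{theorem}[Halfspace theorem in products]\label{thm:product}
Let $X$ be a PI space and let $E$ be a global minimizer in $X\times\R$. If
$\Sigma_E$ is nonempty and $t$ is bounded below on $\Sigma_E$, then $E$
coincides almost everywhere with $\{t>s\}$ or $\{t<s\}$ for some $s\in\R$.
\end{theorem}

The theorem applies to every complete manifold with $\Ric\ge0$ \cite{Bus}, to
every manifold bi-Lipschitz to one of these, and to every $\mathrm{RCD}(0,N)$
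space \cite{Raj}. Under a Ricci bound the one-sided hypothesis can be relaxed
to its optimal form. For $x_0\in\Sigma_E$, put
\[
 \beta(E)=\limsup_{R\to\infty}\ \frac1R\sup_{\Sigma_E\cap B_R(x_0)}\max\{-t,0\}.
\]

\begin{theorem}[Sharp growth under nonnegative Ricci curvature]\label{thm:ricci}
There are $\beta_0(n)>0$ and $C(n)$ with the following property. Let $M^n$ be
a complete connected manifold with $\Ric\ge0$, and let $E$ be a global
minimizer in $M\times\R$ with $\Sigma_E\ne\varnothing$ and $\beta(E)<\beta_0$.
Then $\Sigma_E$ is the graph of a smooth function $u:M\to\R$, and
\[
 \sup_M|Du|\le C\beta(E).
\]
In particular, if $\beta(E)=0$, then $E$ is a horizontal halfspace.
\end{theorem}

\begin{remark}
For graphs, Theorem~\ref{thm:ricci} is due to Ding \cite{Ding25}; our proof is
different even in that case. Tilted hyperplanes show that the condition
$\beta(E)=0$ is sharp. The Simons cone in $\R^7\times\R$ has
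$\beta(E)=1/\sqrt2$, so graphicality requires smallness. By \cite{CGMR}, a
nonconstant entire minimal graph with bounded gradient forces all tangent
cones at infinity of $M$ to split off a line. The same therefore holds
whenever $0<\beta(E)<\beta_0$.
\end{remark}

Both theorems depend on a local estimate that does not use the product
metric. Suppose that $N=W\times\R$ as a topological space. The sets
$L_s=\{t=s\}$ are the \emph{leaves}. We write $\partial_tf$ for the derivative
along the lines $\{y\}\times\R$, and $|\nabla_Lf|$ for the slope of the
restriction of $f$ to the leaves.

\begin{definition}\label{def:fol}
A proper metric space $N=W\times\R$ with a measure $m=\mu\otimes dt$ is a
\emph{calibrated PI foliation} with constants $\Lambda\ge1$ and
$p\in(1,\infty)$ if the following conditions hold.
\begin{enumerate}[label=(F\arabic*)]
\item The function $t$ is $1$-Lipschitz, and $d((y,s),(y,s'))=|s-s'|$.
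\item For every locally Lipschitz $f$, almost everywhere,
\[
 \Lambda^{-1}|\nabla_Lf|^p\le|\nabla f|^p-|\partial_tf|^p\le\Lambda|\nabla_Lf|^p .
\]
\item Every leaf $(L_s,d,\mu)$ is a PI space with constant $\Lambda$.
\end{enumerate}
\end{definition}

Constants that depend only on $\Lambda$ and $p$ are called \emph{structural}.

\begin{theorem}[Harnack inequality for the height]\label{thm:harnack}
In a calibrated PI foliation there are structural constants $c\in(0,1)$ and
$C>1$ such that, if $E$ is a minimizer in $B_R(x)$ and $t\ge0$ on
$\Sigma_E\cap B_R(x)$, then
\[
 t(z')\le C\,t(z)\qquad\text{for all }z,z'\in\Sigma_E\cap B_{cR}(x).
\]
\end{theorem}

\begin{corollary}\label{cor:liouville}
There is a structural $\alpha>0$ such that, if $E$ is a global minimizer in a
calibrated PI foliation, $x_0\in\Sigma_E$, and
$t\ge-o(R^\alpha)$ on $\Sigma_E\cap B_R(x_0)$ as $R\to\infty$, then $E$
coincides almost everywhere with $\{t>t(x_0)\}$ or $\{t<t(x_0)\}$.
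\end{corollary}

\begin{corollary}\label{cor:examples}
The conclusion of Corollary~\ref{cor:liouville} holds in each of the following
settings.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $N$ is a complete Riemannian manifold, $t$ is smooth,
$\Lambda^{-1}\le|\nabla t|\le\Lambda$, and the level sets of $t$ are minimal
hypersurfaces which, with their area measure and the ambient distance, are PI
spaces with constant $\Lambda$.
\item $N$ is a Carnot group with its horizontal perimeter, $t$ is the
homomorphism dual to a unit horizontal vector $X_1$, and $\ker t$ is generated
by the horizontal vectors orthogonal to $X_1$. This holds for every $X_1$ in
the Heisenberg group $\mathbb H^n$ when $n\ge2$.
\item $N=\R^{n+1}$ carries the perimeter $\int\Phi(\nu)$ of a norm $\Phi$, and
$t=e\cdot x$ with $\Phi(e)=1$. There are $p\in(1,\infty)$ and a vector $w$
with $e\cdot w=1$ such that $\Phi(e+\xi)-1$ is comparable to $|\xi|^p$ for
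small $\xi\perp w$.
\end{enumerate}
\end{corollary}

Case (i) includes periodic metrics on $\R^{n+1}$ with a minimal foliation
$t=\omega\cdot x+\text{(periodic)}$, $\partial_{n+1}t>0$, such as those
constructed by Moser \cite{Mos}. We know of no earlier halfspace theorem for
minimizers in $\mathbb H^n$, $n\ge2$. Case (iii) contains the even case of
Yang's theorem. It requires neither smoothness nor ellipticity away from
$\pm e$, and it allows the $\ell^p$ norm with a coordinate wall.

\begin{remark}
The Poincar\'e inequality cannot be omitted from Theorem~\ref{thm:product}.
For $n\ge3$, the metric $ds^2+(1+s^2)g_{\mathbb S^{n-1}}$ is doubling, and
$u'/\sqrt{1+u'^2}=\frac12(1+s^2)^{-(n-1)/2}$ defines a bounded nonconstant
minimal graph over it. In (F3) the inequality is needed on the leaves, and not
just on $N$. In the Engel group, with $X_1=\partial_1$ and
$X_2=\partial_2+x_1\partial_3+\frac12x_1^2\partial_4$, the set
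$\{x_2>0,\ 2x_2x_4>x_3^2\}$ of \cite{BL} is calibrated by $X_2$ and lies in
$\{x_2>0\}$. Finally, $p=1$ must be excluded, since a quadrant minimizes the
$\ell^1$ perimeter in the plane. We make no claim about $\mathbb H^1$ or about
non-even integrands.
\end{remark}

The central step is the following quantitative version of the wall rigidity
in \cite{Yang}. Call a triple $(U,x,r)$ \emph{admissible} if $x\in L_0$, the
set $U$ is a minimizer in $B_{20\Lambda r}(x)$, and
$U\cap B_{20\Lambda r}(x)\cap\{t<0\}$ is null.

\begin{proposition}[Quantitative wall rigidity]\label{prop:wall}
There are structural constants $c_1,\varepsilon\in(0,1)$ with the following
property. Let $(U,x,r)$ be admissible, with $x=(y,0)$. If
$(y,c_1r)\in\Sigma_U$, then $U\cap B_r(x)\cap\{t<\varepsilon r\}$ is null.
\end{proposition}

Thus a minimizer that comes close to the wall has no second sheet at a
definite height. In the proof, near contact forces $U$ to fill most of every
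thin slab above the contact height. We peel off such a slab. The part of
$U^c$ that remains above it satisfies the inequalities of a minimizer lying
over a wall, up to a small leak through the cut. At a horizontal scale much
larger than its height, this defect must either disappear or fill a definite
portion of a slab. The second alternative is the double wall, and the contact
estimate has already excluded it.

Several other ideas are borrowed. The iterations are De Giorgi's, and the
density estimate is standard in PI spaces \cite{KKLS}. Isoperimetric
inequalities on slices were used to bound the height of minimizers by
Schoen--Simon \cite{SS82} and, in $\mathbb H^n$, by Monti--Vittone \cite{MV}.
The point selection that completes the Harnack inequality is DiBenedetto's
\cite{DiB}. The truncated tilt function used for Theorem~\ref{thm:ricci} is
Bellettini's \cite{Bel}, and refines a stability inequality of Schoen and
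Simon \cite{SS81}.

Section~\ref{sec:prelim} collects facts about the foliation, and
Section~\ref{sec:comparison} derives the inequalities satisfied by minimizers.
Wall contact is treated in Section~\ref{sec:contact}, and
Proposition~\ref{prop:wall} is proved in Section~\ref{sec:peeling}.
Section~\ref{sec:harnack} contains the proofs of Theorems~\ref{thm:harnack}
and~\ref{thm:product} and of the corollaries. Section~\ref{sec:ricci} is
devoted to Theorem~\ref{thm:ricci}.

\section{Preliminaries}\label{sec:prelim}

Until the end of the proof of Corollary~\ref{cor:liouville}, $N$ is a
calibrated PI foliation, and $c,C$ denote positive structural constants.
Definition~\ref{def:fol} is unchanged if $t$ is replaced by $s\pm t$. The
complement of a minimizer is a minimizer with the same boundary. For
$x=(y,s_0)$ we write
\[
 x_s=(y,s),\qquad v(x,r)=\mu\bigl(L_{t(x)}\cap B_r(x)\bigr).
\]
Integrals over subsets of $N$ are taken with respect to $m$ unless another
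measure is shown.

\begin{lemma}[Volume comparison]\label{lem:volume}
If $K\ge1$, $d(x,x')\le Kr$ and $r'\le Kr$, then $v(x',r')\le C(K)v(x,r)$.
Moreover,
\[
 m\bigl(B_r(x)\cap\{a<t<b\}\bigr)\le C(b-a)v(x,r),
 \qquad m(B_r(x))\ge c\,r\,v(x,r).
\]
\end{lemma}

\begin{proof}
The vertical projection of a leaf onto $L_{t(x)}$ preserves $\mu$ and moves
points by the difference of the heights. It maps $L_{t(x')}\cap B_{r'}(x')$
into $B_{3Kr}(x)$, and each slice of $B_r(x)$ into $B_{2r}(x)$. Also, $B_r(x)$
contains the part of the cylinder over $L_{t(x)}\cap B_{r/2}(x)$ where
$|t-t(x)|<r/2$. The assertions now follow from doubling on $L_{t(x)}$.
\end{proof}

In particular $m$ is doubling. In a doubling space, a density point $x$ of a
set $A$ satisfies $\operatorname{dist}(x',A)=o(d(x,x'))$ as $x'\to x$. Hence
the slope of a Lipschitz function vanishes almost everywhere on each of its
level sets.

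\begin{lemma}[Sobolev inequality]\label{lem:sobolev}
There is a structural $\delta\in(0,1)$ such that every Lipschitz function
$u\ge0$ vanishing outside $B_{2r}(x)$ satisfies
\[
 \int u^{1+\delta}\le C\Bigl(\frac1{v(x,r)}\int|\nabla u|\Bigr)^\delta
 \int\bigl(r|\nabla_Lu|+u\bigr).
\]
\end{lemma}

\begin{proof}
By \cite[Theorem~5.1]{HK}, on a PI space the left side of the Poincar\'e
inequality can be replaced by the normalized $L^q$ norm for some structural
$q>1$, after enlarging the constants. Put $\delta=1-1/q$. For
$|s-t(x)|<2r$, apply this on $L_s\cap B_{4r}(x_s)$ to $u_s=u(\cdot,s)$.
Lemma~\ref{lem:volume} gives
\[
 \|u_s\|_{L^q(\mu)}\le Cv(x,r)^{-\delta}\int_{L_s}(r|\nabla_Lu|+u)\,d\mu .
\]
By H\"older's inequality,
$\int u_s^{1+\delta}d\mu\le\|u_s\|_{L^q}\|u_s\|_{L^1}^\delta$. Integration
along vertical lines gives $\|u_s\|_{L^1}\le\int|\nabla u|$. Now integrate
in $s$.
\end{proof}

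\begin{lemma}[Phases away from the boundary]\label{lem:phase}
Let $I$ be an open interval. If $\Sigma_E$ does not meet
$B_{4\Lambda r}(x)\cap\{t\in I\}$, then $E$ or $E^c$ is null in
$B_r(x)\cap\{t\in I\}$.
\end{lemma}

\begin{proof}
On the first of these open sets, $\chi_E$ agrees almost everywhere with a
locally constant function $\chi$. This function has zero slope and is
Lipschitz on compact subsets. For $s\in I$ with $|s-t(x)|<r$, the Poincar\'e
inequality shows that $\chi$ is constant on
$L_s\cap B_{2r}(x_s)\supset L_s\cap B_r(x)$. The constant $\chi(x_s)$ is
locally constant in $s$, and hence independent of $s$.
\end{proof}

Condition (F2) enters only through the next lemma.

\begin{lemma}[Excess and tangential slope]\label{lem:algebra}
For every locally Lipschitz $f$, almost everywhere,
\begin{equation}\label{eq:alg1}
 |\nabla_Lf|\le C\bigl(|\nabla f|-\partial_tf\bigr)^{1/p}|\nabla f|^{1-1/p}.
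\end{equation}
If $f+t$ is $K$-Lipschitz, then, almost everywhere,
\begin{equation}\label{eq:alg2}
 |\nabla f|+\partial_tf\le CK^p.
\end{equation}
\end{lemma}

\begin{proof}
Let $a=|\nabla f|$ and $b=|\partial_tf|\le a$. Then
$pb^{p-1}(a-b)\le a^p-b^p\le pa^{p-1}(a-b)$. The second inequality and (F2)
give \eqref{eq:alg1}. Suppose that $f+t$ is $K$-Lipschitz. If $K\le1/2$, then
$b=-\partial_tf\ge1/2$ and $|\nabla_Lf|\le K$, so the first inequality gives
\eqref{eq:alg2}. If $K>1/2$, then $|\nabla f|+\partial_tf\le2K\le(2K)^p$.
\end{proof}

We shall also use the elementary iteration lemma: if $Y_j\ge0$ and
$Y_{j+1}\le C_0\,32^jY_j^{1+\delta}$ for all $j$, then $Y_j\to0$, provided
$Y_0$ is smaller than a positive constant depending only on $C_0$ and
$\delta$.

\section{Comparison inequalities for minimizers}\label{sec:comparison}

This section turns minimality into estimates in thin slabs. The last of them
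is a clearing lemma that tolerates a leak through the bottom of the slab. That
tolerance will allow us to apply it to the peeled defect.

Let $G$ be a minimizer in $\Omega$ and fix an open set $\Omega'\Subset\Omega$.
Choose locally Lipschitz functions $f_i:\Omega'\to[0,1]$ with $f_i\to\chi_G$
in $L^1(\Omega')$ and $\int_{\Omega'}|\nabla f_i|\to P(G;\Omega')$. Along a
subsequence there are nonnegative measures on $\Omega'$ such that
\[
 |\nabla f_i|\,m\rightharpoonup\ma,\qquad
 |\nabla_Lf_i|\,m\rightharpoonup\ms,\qquad
 (|\nabla f_i|-\partial_tf_i)\,m\rightharpoonup\me .
\]
They record the area, the tangential slope and the excess of the boundary.
Clearly $\ms\le\ma$. The excess vanishes when $G$ is the upper side of a leaf.
In each application, $\Omega'$ is a ball containing the supports of all test
functions.

\begin{lemma}[Basic inequalities]\label{lem:basic}
Let $\zeta:N\to[0,1]$ be Lipschitz with compact support in $\Omega'$. Then
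\begin{gather}
 \int\zeta\,d\ma\le\int_G|\nabla\zeta|,\qquad
 \int\zeta\,d\me\le\int_G\bigl(|\nabla\zeta|+\partial_t\zeta\bigr),
 \label{eq:basic}\\
 \int\zeta\,d\ms\le C\Bigl(\int\zeta\,d\me\Bigr)^{1/p}
 \Bigl(\int\zeta\,d\ma\Bigr)^{1-1/p}.\label{eq:holder}
\end{gather}
Inequality \eqref{eq:holder} also holds for indicator functions of compact
sets. If $\zeta$ vanishes outside $B_{2r}(x)$, then
\begin{equation}\label{eq:setsob}
 m(G\cap\{\zeta=1\})\le C\Bigl(\frac1{v(x,r)}\int_G|\nabla\zeta|\Bigr)^\delta
 \Bigl(r\int\zeta\,d\ms+\int_G\bigl(r|\nabla_L\zeta|+\zeta\bigr)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
For $s\in(0,1)$, the set $\{(1-\zeta)\chi_G>s\}$ differs from $G$ only in
$\spt\zeta$. Minimality and the coarea formula \cite{Mir} show that
$P(G;\Omega')$ is at most the total variation of $(1-\zeta)\chi_G$ in
$\Omega'$. Approximating this function by $(1-\zeta)f_i$, we obtain
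\[
 P(G;\Omega')\le P(G;\Omega')-\int\zeta\,d\ma+\int_G|\nabla\zeta| .
\]
This is the first inequality in \eqref{eq:basic}. The second follows because
$m$ is a product measure, so that
$-\int\zeta\,\partial_tf_i=\int f_i\,\partial_t\zeta\to\int_G\partial_t\zeta$.
For \eqref{eq:holder}, apply \eqref{eq:alg1} and H\"older's inequality to $f_i$
and pass to the limit. Indicators of compact sets are decreasing limits of
such test functions. Finally, apply Lemma~\ref{lem:sobolev} to $\zeta f_i$,
let $i\to\infty$, and use the first inequality in \eqref{eq:basic}. This gives
\eqref{eq:setsob}.
\end{proof}

\begin{lemma}[Density]\label{lem:density}
If $G$ is a minimizer in $B_{2r}(x)$ and $x\in\Sigma_G$, then
$m(G\cap B_r(x))\ge c\,r\,v(x,r)$.
\end{lemma}

\begin{proof}
Put $r_j=(1+2^{-j})r/2$ and $Y_j=m(G\cap B_{r_j}(x))/(r\,v(x,r))$. Use in
\eqref{eq:setsob} a radial cutoff between $B_{r_{j+1}}(x)$ and $B_{r_j}(x)$.
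Since $\ms\le\ma$, \eqref{eq:basic} gives $Y_{j+1}\le C4^jY_j^{1+\delta}$. If
$Y_0$ were too small, $G\cap B_{r/2}(x)$ would be null, contrary to
$x\in\Sigma_G$.
\end{proof}

\begin{lemma}[Slab estimate]\label{lem:slab}
Let $r'<r''$, with $\overline{B_{r''}(x)}\subset\Omega'$. Let $0<b\le h\le k$
and $0<\ell\le k$. Put $K=2k/(r''-r')$ and
\[
 V=m\bigl(G\cap B_{r''}(x)\cap\{-\ell<t<h\}\bigr),\qquad
 Q=\frac1\ell\,m\bigl(G\cap B_{r''}(x)\cap\{-\ell<t<0\}\bigr).
\]
There is a Lipschitz function $\zeta:N\to[0,1]$ that equals $1$ on
$\{d(\cdot,x)\le r',\ 0\le t\le h-b\}$, vanishes outside
$B_{r''}(x)\cap\{-\ell<t<h\}$, and satisfies
\[
 \int\zeta\,d\ma\le\int_G|\nabla\zeta|\le\frac{1+K}bV+Q,\qquad
 \int\zeta\,d\me\le\frac{CK^p}bV+2Q,\qquad
 \int_G|\nabla_L\zeta|\le\frac KbV .
\]
\end{lemma}

\begin{proof}
With $\tau(s)=\min\{1,s_+\}$, define
\[
 \zeta=\tau\Bigl(1+\frac t\ell\Bigr)\,\tau\Bigl(\frac fb\Bigr),
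 \qquad f=h-t-K\bigl(d(\cdot,x)-r'\bigr)_+ .
\]
Where $\zeta>0$ we have $-\ell<t<h$ and $K(d(\cdot,x)-r')_+<h+\ell\le2k$. This
gives the assertion about the support. The slope of $\tau(f/b)$ vanishes
almost everywhere outside $\{0<f<b\}$. On that set we use $|\nabla f|\le1+K$,
$|\nabla_Lf|\le K$ and \eqref{eq:alg2}. The factor $\tau(1+t/\ell)$ is
constant on leaves, and its derivative contributes the terms $Q$ and $2Q$.
The estimates follow from the product rule and \eqref{eq:basic}.
\end{proof}

\begin{lemma}[Clearing with a leak]\label{lem:clear}
For each $\sigma\in(0,1)$ there is $\delta_0(\sigma)\in(0,1)$, depending only
on $\sigma,\Lambda,p$, with the following property. Let $G$ be a minimizer in
$B_{3r}(x)$, let $0<\ell\le k\le r$, and put
$Q=\ell^{-1}m(G\cap B_{2r}(x)\cap\{-\ell<t<0\})$. If
\[
 m\bigl(G\cap B_{2r}(x)\cap\{0<t<k\}\bigr)\le\delta_0(\sigma)\,k\,v(x,r),
\]
then
\begin{equation}\label{eq:clear}
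 m\bigl(G\cap B_r(x)\cap\{0<t<(1-\sigma)k\}\bigr)\le k\,(r/k)^p\,Q .
\end{equation}
\end{lemma}

\begin{proof}
Write $v=v(x,r)$, $r_j=(1+2^{-j})r$ and $k_j=(1-\sigma+\sigma2^{-j})k$. Set
\[
 Y_j=\frac{m\bigl(G\cap B_{r_j}(x)\cap\{0<t<k_j\}\bigr)}{kv},\qquad
 \omega=\Bigl(\frac rk\Bigr)^p\frac Qv,\qquad Z_j=Y_j+\omega .
\]
Apply Lemma~\ref{lem:slab} with $r'=r_{j+1}$, $r''=r_j$, $h=k_j$ and
$b=k_j-k_{j+1}=\sigma2^{-j-1}k$. Then $K=2^{j+2}k/r$, $V\le kvZ_j$ and
$Q\le(k/r)^pvZ_j$. Hence
\[
 \int\zeta\,d\ma\le\int_G|\nabla\zeta|\le\frac C\sigma4^jvZ_j,\qquad
 \int\zeta\,d\me\le\frac C\sigma2^{(p+1)j}\Bigl(\frac kr\Bigr)^pvZ_j .
\]
By \eqref{eq:holder} and the last estimate in Lemma~\ref{lem:slab},
\[
 r\int\zeta\,d\ms+\int_G\bigl(r|\nabla_L\zeta|+\zeta\bigr)\le\frac C\sigma8^jkvZ_j .
\]
Inserting these bounds in \eqref{eq:setsob} gives
\[
 Y_{j+1}\le C\sigma^{-2}32^j(Y_j+\omega)^{1+\delta}.
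\]
The sequence $Y_j$ is nonincreasing. If its limit exceeded $\omega$, we would
have $Y_j+\omega\le2Y_j$ for all $j$. For $\delta_0(\sigma)$ small, the
iteration lemma would then give $Y_j\to0$, a contradiction. Thus
$\lim Y_j\le\omega$, which implies \eqref{eq:clear}.
\end{proof}

\section{Wall contact}\label{sec:contact}

We now prove a substitute for the principle that a minimizer touching a wall
has full trace on it. We state it in contrapositive form: if the complement
fills a definite portion of a thin slab, then the minimizer stays away from
the wall.

\begin{lemma}[Wall contact]\label{lem:contact}
For each $\theta\in(0,1)$ there is $\lambda(\theta)\in(0,1/2]$, depending only
on $\theta,\Lambda,p$, with the following property. Let $(U,x,r)$ be
admissible and let $0<k\le\lambda(\theta)r$. If
\begin{equation}\label{eq:contact-hyp}
 m\bigl(U^c\cap B_r(x)\cap\{0<t<k\}\bigr)\ge\theta\,k\,v(x,r),
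\end{equation}
then $U\cap B_{2r}(x)\cap\{t<\lambda(\theta)k\}$ is null.
\end{lemma}

\begin{proof}
Write $v=v(x,r)$, and let $f_i,\ma,\ms,\me$ be associated with $U$ in
$\Omega'=B_{18\Lambda r}(x)$. For $0<h\le k$, let
\[
 S_h=\{d(\cdot,x)\le8\Lambda r,\ 0\le t\le h\}.
\]
Apply Lemma~\ref{lem:slab} with $r'=8\Lambda r$, $r''=16\Lambda r$, $b=h$, and
with its three parameters $h,k,\ell$ all equal to $2h$. Admissibility gives
$Q=0$, and $V\le Chv$ by Lemma~\ref{lem:volume}. Since $K\le h/r$, we obtain
\begin{equation}\label{eq:thin}
 \ma(S_h)\le Cv,\qquad \me(S_h)\le C(h/r)^pv .
\end{equation}

We first show that $U$ has no extensive upper sheet. Let
\[
 D=\{y\in W:(y,0)\in B_{5r}(x)\},\qquad A(s)=\mu\{y\in D:(y,s)\in U\}.
\]
Then $\mu(D)\le\Lambda^3v$ and
\[
 B_{4r}(x)\cap\{0<t<h\}\subset D\times[0,h]\subset S_h .
\]
For $0<s<s'<h$,
\[
 \int_D\bigl(f_i(y,s)-f_i(y,s')\bigr)\,d\mu(y)
 \le\int_{S_h}\bigl(|\nabla f_i|-\partial_tf_i\bigr).
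\]
Along a subsequence, $f_i(\cdot,s)\to\chi_U(\cdot,s)$ in $L^1(D)$ for all $s$
outside a null subset of $(0,k)$, which we discard. By \eqref{eq:thin},
\begin{equation}\label{eq:monotone}
 A(s)\le A(s')+C(h/r)^pv\qquad(0<s<s'<h\le k).
\end{equation}
Put $k_1=\theta k/(2\Lambda^3)$. By \eqref{eq:contact-hyp}, some
$s'\in(k_1,k)$ satisfies $\mu(D)-A(s')\ge\theta v/2$. If $\lambda(\theta)$ is
small, \eqref{eq:monotone} gives
\begin{equation}\label{eq:lower}
 \mu(D)-A(s)\ge\theta v/4\qquad(0<s<k_1).
\end{equation}

Next we use the Poincar\'e inequality on the leaves. For $0<s<k$, the set
$D\times\{s\}$ lies in $L_s\cap B_{7r}(x_s)$. Therefore
\[
 \int_D\int_D|f_i(y,s)-f_i(y',s)|\,d\mu\,d\mu
 \le Cvr\int_{L_s\cap B_{7\Lambda r}(x_s)}|\nabla_Lf_i|\,d\mu .
\]
The left side tends to $2A(s)(\mu(D)-A(s))$. Let $h\le k_1$ and put
$T_h=S_h\cap\{t\ge h/2\}$. Integrate over $s\in(h/2,h)$, pass to the limit,
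and use \eqref{eq:lower}, \eqref{eq:holder} and \eqref{eq:thin}. The result is
\[
 \frac2h\int_{h/2}^hA(s)\,ds\le\frac{Cr}{\theta h}\,\ms(T_h)
 \le\frac C\theta\,v\Bigl(\frac{\ma(T_h)}v\Bigr)^{1-1/p}.
\]
The sets $T_h$ with $h=4^{-j}k_1$, $1\le j\le J$, are disjoint subsets of
$S_k$. One of them has $\ma(T_h)\le Cv/J$. For this $h$,
\eqref{eq:monotone} yields
\[
 A(s)\le\bigl(C\theta^{-1}J^{1/p-1}+C\lambda(\theta)^p\bigr)v
 \qquad(0<s<h/2).
\]
Because $p>1$, we can take $J=J(\theta)$ large and $\lambda(\theta)$ small so
that the right side is at most $\delta_0(1/2)v$. Apply Lemma~\ref{lem:clear}
with radius $2r$, height $h/2$, $\sigma=1/2$ and $Q=0$. It shows that
$U\cap B_{2r}(x)\cap\{t<h/4\}$ is null. It remains to decrease
$\lambda(\theta)$ so that $\lambda(\theta)k\le4^{-J-1}k_1$.
\end{proof}

\begin{corollary}[Propagation of a gap]\label{cor:gap}
There are structural constants $\lambda_0\in(0,1/2]$ and $\gamma\ge1$ with the
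following property. Let $(U,x,R)$ be admissible, $r\le R$, and
$0<k\le\lambda_0r$. If $U\cap B_r(x)\cap\{t<k\}$ is null, then so is
\[
 U\cap B_R(x)\cap\bigl\{t<(r/2R)^\gamma k\bigr\}.
\]
\end{corollary}

\begin{proof}
For $k\le r/2$, the slab $B_r(x)\cap\{0<t<k\}$ has measure at least
$k\,v(x,r/2)\ge k\,v(x,r)/\Lambda$. Let $\lambda_0=\lambda(1/(2\Lambda))$ and
define $\gamma$ by $2^{-\gamma}=\lambda_0$. Lemma~\ref{lem:contact} shows that
the hypothesis for $(r,k)$ implies the hypothesis for $(2r,\lambda_0k)$.
Repeat this until the radius first reaches or exceeds $R$. The number $j$ of
steps satisfies $2^jr<2R$.
\end{proof}

\section{Peeling the wall and removing the defect}\label{sec:peeling}

Lemma~\ref{lem:contact} bounds the proportion of $U^c$ in a slab of height $k$
by $\theta$ only when $k/r\le\lambda(\theta)$. The density estimate for a
sheet at height $k$ also degenerates as $k/r\to0$, so the two estimates do not
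contradict each other directly. We therefore use wall contact at two heights.
At the lower height it makes the leak through the cut small. At the upper
height it supplies the hypothesis of the clearing lemma for the defect.

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
Write $E=U^c$ and $v=v(x,r)$, and set
\[
 \theta_1=\frac{\delta_0(1/2)}{2\Lambda},\qquad
 k=\frac{\lambda(\theta_1)}2\,r,\qquad c_1=\frac k{4r}.
\]
Let $\theta_2\in(0,1)$ be a structural constant to be chosen last, and put
\[
 \ell=\min\{\lambda(\theta_2)r,\ k/8\},\qquad
 \varepsilon r=\min\{2\lambda(\theta_1)k,\ \lambda(\theta_2)\ell\}.
\]
Suppose that $U\cap B_r(x)\cap\{t<\varepsilon r\}$ has positive measure. Then
the conclusion of Lemma~\ref{lem:contact} fails both for $(\theta_1,2k)$ and
for $(\theta_2,\ell)$. Consequently,
\begin{align}
 m\bigl(E\cap B_r(x)\cap\{0<t<2k\}\bigr)&\le2\theta_1kv\le\delta_0(1/2)\,k\,v(x,r/2),
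 \label{eq:no-double}\\
 m\bigl(E\cap B_r(x)\cap\{0<t<\ell\}\bigr)&\le\theta_2\,\ell\,v .
 \label{eq:small-leak}
\end{align}

Peel off the layer $\{t\le\ell\}$, and consider the defect $E\cap\{t>\ell\}$.
We apply Lemma~\ref{lem:clear} to the minimizer $E$, with height function
$t-\ell$, radius $r/2$, height $k$ and $\sigma=1/2$. Its hypothesis follows
from \eqref{eq:no-double}, and \eqref{eq:small-leak} says that the leak
satisfies $Q\le\theta_2v$. Hence
\begin{equation}\label{eq:defect}
 m\bigl(E\cap B_{r/2}(x)\cap\{\ell<t<\ell+k/2\}\bigr)
 \le\lambda(\theta_1)^{-p}\,\theta_2\,kv .
\end{equation}

The point $z=(y,k/4)$ belongs to $\Sigma_E$ by assumption. The ball
$B_{k/8}(z)$ lies in $B_{r/2}(x)\cap\{\ell<t<\ell+k/2\}$. Since $k/r$ is
structural and independent of $\theta_2$, Lemmas~\ref{lem:density} and
\ref{lem:volume} bound the left side of \eqref{eq:defect} from below by
$ckv$, with $c$ independent of $\theta_2$. Choosing
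$\theta_2<c\lambda(\theta_1)^p$ gives a contradiction.
\end{proof}

\section{Proofs of the Harnack inequality and the halfspace theorems}
\label{sec:harnack}

The Harnack inequality is obtained by selecting a point of nearly maximal
height, producing a gap below it, and propagating that gap.
Proposition~\ref{prop:wall} handles the case in which the boundary is not flat
at the selected scale.

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
Write $\Sigma=\Sigma_E$. After recentering and halving $R$, it suffices to
prove the following assertion for a small structural $c_2>0$. If
$x_0\in\Sigma$, the hypotheses hold in $B_R(x_0)$, and $\rho=c_2R$, then
\begin{equation}\label{eq:goal}
 t\le C\,t(x_0)\qquad\text{on }\Sigma\cap B_{\rho/2}(x_0).
\end{equation}
If $t(x_0)\ge\rho$, this follows because $t$ is $1$-Lipschitz. Assume that
$t(x_0)<\rho$. By Lemma~\ref{lem:phase}, one of $E$ and $E^c$ is null in
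$B_{R/(4\Lambda)}(x_0)\cap\{t<0\}$. Call it $U$. Put $R'=4\rho/c_1$, and choose
$c_2$ so small that $3\rho+20\Lambda R'<R/(4\Lambda)$. Then $(U,x,R')$ is
admissible for every $x\in L_0\cap B_{3\rho}(x_0)$.

With $\gamma$ as in Corollary~\ref{cor:gap}, maximize
\[
 F(z)=t(z)\bigl(1-d(z,x_0)/\rho\bigr)^\gamma
\]
over the compact set $\Sigma\cap\{d(\cdot,x_0)\le\rho\}$. If the maximum is
zero, \eqref{eq:goal} is clear. Otherwise let it be attained at $z$, and put
\[
 h=t(z)\in(0,2\rho),\qquad 2a=\rho-d(z,x_0)>0,\qquad H=2^\gamma h .
\]
Maximality gives
\begin{equation}\label{eq:upper}
 t\le H\qquad\text{on }\Sigma\cap B_a(z).
\end{equation}
Let $x\in L_0$ be the point below $z$. Then $d(x,x_0)<3\rho$. We claim that
there is a radius $r_*$ such that
\begin{equation}\label{eq:claim}
 \max\{h,ca\}\le r_*\le R',\qquad U\cap B_{r_*}(x)\cap\{t<ch\}\text{ is null}.
\end{equation}
Let $\kappa>0$ be a small structural constant, fixed in the second case below.

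If $h\ge\kappa a$, Proposition~\ref{prop:wall} with radius $r_*=h/c_1$ proves
\eqref{eq:claim}.

Suppose that $h<\kappa a$. Put $r=a/(12\Lambda)$, so that
$H\le12\Lambda2^\gamma\kappa r$, and take $\kappa$ small enough that $H\le r$.
By \eqref{eq:upper} and Lemma~\ref{lem:phase}, one of $U$ and $U^c$ is null in
$B_{3r}(z)\cap\{t>H\}$. If it were $U$, then
$m(U\cap B_r(z))\le CH\,v(z,r)$, which contradicts Lemma~\ref{lem:density} for
small $\kappa$. So it is $U^c$.

Consider Lemma~\ref{lem:clear} for $U^c$, with center $z$, radius $r$, height
function $H-t$, $k=\ell=H$ and $\sigma=2^{-\gamma-1}$. The leak is zero. The
conclusion would say that $U^c$ is null in $B_r(z)\cap\{h/2<t<H\}$, which is a
neighborhood of $z\in\Sigma$. Hence the hypothesis fails, and
\[
 m\bigl(U^c\cap B_{3r}(x)\cap\{0<t<H\}\bigr)
 \ge\delta_0(\sigma)H\,v(z,r)\ge\theta H\,v(x,3r)
\]
for a structural $\theta\in(0,1)$ that does not depend on $\kappa$. Decrease
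$\kappa$ so that $H\le3\lambda(\theta)r$. Lemma~\ref{lem:contact} now gives
\eqref{eq:claim} with $r_*=6r$.

We may assume that $c\le\lambda_0$ in \eqref{eq:claim}. By
Corollary~\ref{cor:gap}, $U$ is null in
$B_{R'}(x)\cap\{t<(r_*/2R')^\gamma ch\}$. The point $x_0$ lies in
$\Sigma\cap B_{R'}(x)$, and so cannot belong to this open set. Thus
\[
 t(x_0)\ge(r_*/2R')^\gamma ch\ge c\,h\,(2a/\rho)^\gamma=cF(z).
\]
Since $t\le2^\gamma F(z)$ on $\Sigma\cap B_{\rho/2}(x_0)$, this proves
\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
Normalize $t(x_0)=0$, and let $\omega(R)=-\inf_{\Sigma_E\cap B_R(x_0)}t\ge0$.
Theorem~\ref{thm:harnack}, applied with height function $t+\omega(R)$ and
$z'=x_0$, gives
\[
 \omega(R)\le C\bigl(\omega(R)-\omega(cR)\bigr).
\]
Define $\alpha>0$ by $c^\alpha=1-1/C$. Then
$\omega(R)\le c^{j\alpha}\omega(c^{-j}R)\to0$ as $j\to\infty$. Hence $t\ge0$
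on $\Sigma_E$. A second application of the theorem, with $z=x_0$, gives
$\Sigma_E\subset L_0$. By Lemma~\ref{lem:phase}, $\chi_E$ is almost everywhere
constant on each side of $L_0$. The two constants differ because $\Sigma_E$ is
nonempty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
A PI space is proper, and (F1) and (F3) are immediate. By
Corollary~\ref{cor:liouville}, it suffices to verify the tensorization identity
\begin{equation}\label{eq:tensor}
 |\nabla f|^2=|\partial_tf|^2+|\nabla_Lf|^2\qquad\text{a.e.}
\end{equation}
This is known (compare \cite{APS}), and we include the short argument. By the
theorems of Lusin and Egorov, almost all of $X\times\R$ is covered by countably
many compact sets $K$ on which $\partial_tf$ is continuous and the vertical
difference quotients converge uniformly. For almost every $(y,s)\in K$, the
point $y$ is a density point of the section $K_s$. Every $y'$ is then within
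$o(d(y,y'))$ of a point of $K_s$. Since $f$ is locally Lipschitz,
\[
 f(y',s+h)-f(y,s)=f(y',s)-f(y,s)+h\,\partial_tf(y,s)+o\bigl(d(y,y')+|h|\bigr).
\]
The Cauchy--Schwarz inequality gives ``$\le$'' in \eqref{eq:tensor}, and
optimizing in $h$ gives equality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In each case we verify Definition~\ref{def:fol}.

(i) The flow of $\nabla t/|\nabla t|^2$ identifies $N$ with $L_0\times\R$. It
preserves the area measure $\mu$ of the leaves, because they are minimal. By
the coarea formula, $m=\mu\otimes dt=|\nabla t|\vol$. Multiply the metric by
$|\nabla t|^2$. With the new distance and the measure $m$, the quantity
$|\nabla f|\,dm$ is unchanged, and hence so is the perimeter. The new distance
is comparable to the old one, so (F3) persists. The function $t$ now has unit
gradient, which gives (F1), and Rademacher's theorem gives \eqref{eq:tensor}.

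(ii) Let $d$ be the Carnot--Carath\'eodory distance and let $W=\ker t$. The
map $(y,s)\mapsto y\exp(sX_1)$ identifies Haar measure with a product measure,
and (F1) holds. Pansu's differentiability theorem \cite{Pan} shows that,
almost everywhere, $|\nabla f|$ is the length of the horizontal gradient,
$\partial_tf=X_1f$, and $|\nabla_Lf|$ is the length of the component
orthogonal to $X_1$. This is \eqref{eq:tensor}. By hypothesis $W$ is itself a
Carnot group, and hence a PI space \cite[Section~11]{HK}. By homogeneity, its
own distance is comparable to the restriction of $d$. The other leaves are
left translates of $W$, so (F3) holds. The relaxed perimeter equals the
horizontal perimeter by \cite{FSS}. In $\mathbb H^n$ with $n\ge2$, a
hyperplane of the horizontal layer is never isotropic for the symplectic
form, so its brackets span the center.

(iii) Let $d$ be given by the norm dual to $\Phi$, so that
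$|\nabla f|=\Phi(df)$ almost everywhere. Take vertical lines in the direction
$w$. By convexity, $\Phi(ae+\xi)>|a|$ for all $a\in\R$ and all nonzero
$\xi\perp w$. Hence $w$ has dual norm one, and (F1) holds. Writing
$df=ae+\xi$ with $\xi\perp w$, we have $a=\partial_tf$, and $|\nabla_Lf|$ is
comparable to $|\xi|$. The quantity $\Phi(ae+\xi)^p-|a|^p$ is comparable to
$|\xi|^p$. This follows from the hypothesis when $|\xi|/|a|$ is small, and from
homogeneity and compactness otherwise. Thus (F2) holds. The leaves are normed
spaces, so (F3) holds too.
\end{proof}

\section{Sharp growth under nonnegative Ricci curvature}\label{sec:ricci}

Here the Harnack inequality converts one-sided growth into two-sided growth,
and stability then bounds the tilt of the boundary. Let $M$ and $E$ be as in
Theorem~\ref{thm:ricci}, and write $\Sigma=\Sigma_E$. By the Bishop--Gromov
inequality and \cite{Bus}, $M$ is a PI space with constant $\Lambda(n)$. All
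constants in this section depend only on $n$.

We use standard facts about minimizing boundaries \cite{Sim}. The singular set
of $\Sigma$ is closed and has dimension at most $n-7$. The regular part is a
two-sided stable minimal hypersurface. Comparison with balls, together with
Bishop's inequality, gives $\mathcal H^n(\Sigma\cap B_R)\le CR^n$. Below,
gradients, Laplacians and integrals refer to the regular part. Let $\nu$ be
its unit normal and $\mathrm{II}$ its second fundamental form, and put
\[
 \Theta=\langle\nu,\partial_t\rangle,\qquad
 g=|\nabla t|=\sqrt{1-\Theta^2},\qquad
 V=|\mathrm{II}|^2+\Ric(\nu,\nu)\ge|\mathrm{II}|^2 .
\]

\begin{lemma}[Tilt inequality]\label{lem:tilt}
Let $0<k\le1/(2n)$ and $f=(g-k)_+$. For every compactly supported Lipschitz
function $\phi$ on $M\times\R$,
\begin{equation}\label{eq:tilt}
 k^2\int f^2\phi^2\le8n\Bigl(\sup_{\Sigma\cap\spt\phi}t^2\Bigr)\int f^2|\nabla\phi|^2 .
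\end{equation}
\end{lemma}

\begin{proof}
The singular set has zero $2$-capacity in $\Sigma$, and $f\le1$. We may
therefore assume that $\phi$ vanishes near the singular set. Since
$\partial_t$ is parallel, we have $\Delta t=0$, $\Delta\Theta=-V\Theta$ and
$|\nabla\Theta|=|\mathrm{II}(\nabla t,\cdot)|$. As $\mathrm{II}$ is
trace-free, $|\nabla\Theta|^2\le\frac{n-1}nVg^2$. On $\{g>0\}$ it follows that
\[
 g\Delta g=V\Theta^2-\frac{|\nabla\Theta|^2}{g^2}\ge V\Bigl(\frac1n-g^2\Bigr).
\]
Using $g\le1$ and $f\le1$, we obtain on $\{f>0\}$
\[
 -\Delta g\le V\Bigl(g-\frac1n\Bigr)\le V\Bigl(f-\frac1{2n}\Bigr)
 \le\Bigl(1-\frac1{2n}\Bigr)Vf .
\]
Integration by parts and the stability inequality for $f\phi$ give
\[
 \int|\nabla(f\phi)|^2=\int f^2|\nabla\phi|^2-\int\phi^2f\Delta g
 \le\int f^2|\nabla\phi|^2+\Bigl(1-\frac1{2n}\Bigr)\int|\nabla(f\phi)|^2 .
\]
Thus $\int|\nabla(f\phi)|^2\le2n\int f^2|\nabla\phi|^2$. On the other hand,
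testing $\Delta t=0$ with $t(f\phi)^2$ and using the Cauchy--Schwarz inequality
gives
\[
 \int(f\phi)^2g^2\le4\int t^2|\nabla(f\phi)|^2 .
\]
Since $g>k$ wherever $f\ne0$, the last two estimates imply \eqref{eq:tilt}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
Normalize $x_0=(y_0,0)$, and fix $\beta$ with $\beta(E)<\beta<\beta_0$. For
large $R$, the function $t+\beta R$ is nonnegative on $\Sigma\cap B_R(x_0)$.
Theorem~\ref{thm:harnack} therefore gives $R_0$ such that
\begin{equation}\label{eq:twosided}
 |t|\le C\beta R\qquad\text{on }\Sigma\cap B_R(x_0),\quad R\ge R_0 .
\end{equation}
Use in \eqref{eq:tilt} a radial cutoff between $B_R(x_0)$ and $B_{2R}(x_0)$.
For $R\ge R_0$ this gives
\[
 \int_{B_R(x_0)}f^2\le C_1\Bigl(\frac\beta k\Bigr)^2\int_{B_{2R}(x_0)}f^2 .
\]
Choose $k=(2^{n+1}C_1)^{1/2}\beta$, which is at most $1/(2n)$ if $\beta_0$ is
small. Iterating and using the area bound, we find
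\[
 \int_{B_R(x_0)}f^2\le2^{-(n+1)j}\,C\,(2^jR)^n\longrightarrow0
 \qquad(j\to\infty).
\]
Hence $g\le k$ on the regular part of $\Sigma$.

The same bound holds on the regular part of every tangent cone of $\Sigma$,
by smooth convergence at regular points. That regular part is connected
\cite{BG}, so its normal stays within $2k$ of one of the vectors
$\pm\partial_t$. If $\beta_0$ is small, De Giorgi's regularity theorem shows
that the cone is a hyperplane. Thus $\Sigma$ is smooth, and its projection
onto $M$ is a local diffeomorphism.

For small $\beta_0$, \eqref{eq:twosided} implies
\[
 |t|\le C\beta\bigl(R_0+d_M(y,y_0)\bigr)\qquad\text{for }(y,t)\in\Sigma .
\]
The projection is therefore proper, and so it is a finite covering. Ordering
the fibers by height shows that $\Sigma$ is the union of the graphs of smooth
functions $u_1<\dots<u_q$ on $M$.

Suppose that $q\ge2$. Let $D_R\subset M$ be the ball of radius $R$ about
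$y_0$, and transfer the region $\{y\in D_R,\ u_1(y)<t<u_2(y)\}$ to the
opposite phase. This removes two sheets, of total area at least
$2\vol(D_R)$. For almost every large $R$, the lateral area that it adds is at
most
\[
 C\beta R\,P(D_R;M)\le Cn\beta\vol(D_R),
\]
by the Bishop--Gromov inequality. For small $\beta_0$ this contradicts
minimality. Hence $q=1$, and $u=u_1$ satisfies
\[
 |Du|=\frac g{\sqrt{1-g^2}}\le2k\le C\beta .
\]
Letting $\beta\downarrow\beta(E)$ finishes the proof.
\end{proof}

\end{document}
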